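\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{thm}{Theorem}[section]
\newtheorem{la}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Defn}[thm]{Definition}
\newtheorem{Number}[thm]{\!\!}
\newenvironment{defn}{\begin{Defn}\rm}{\end{Defn}}
\newenvironment{numba}{\begin{Number}\rm}{\end{Number}}
\newenvironment{proof}{{\noindent\bf Proof.}}{\nopagebreak\hspace*{\fill}$\Box$\medskip\par}
\newcommand{\Punkt}{\nopagebreak\hspace*{\fill}$\Box$\medskip\par}
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\bO}{{\mathbb O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\ve}{\varepsilon}
\newcommand{\sub}{\subseteq}
\DeclareMathOperator{\id}{id}

\begin{document}
\begin{center}
{\Large\bf Ergodic Theory of Analytic Surface\\[2mm]
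Diffeomorphisms over $p$-adic Fields}\vspace{4mm}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{abstract}
\noindent
We develop a theory of non-uniformly hyperbolic analytic maps over local fields.
In any dimension and characteristic, each hyperbolic measure charges a set
whose first return map is a full shift.
For an analytic diffeomorphism of a compact $p$-adic surface, or a $p$-adic
H\'enon map, of positive entropy, we prove that there are finitely many
ergodic measures of maximal entropy, each Bernoulli and exponentially mixing
up to a period. Moreover, almost every point with a bounded forward orbit and a
positive upper Lyapunov exponent lies in the basin of an SRB measure.
Unlike a real surface, a $p$-adic surface can carry infinitely many
unrelated invariant sets whose entropies are bounded away from~$0$.
\end{abstract}
{\footnotesize {\em Classification}: 37P20 (Primary); 37D25, 37D35, 37C40, 26E30 (Secondary)\\[3mm]
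{\bf Contents}\\[1.5mm]
1. Introduction and statement of main results\dotfill\pageref{secintro}\\
2. Preliminaries and notation\dotfill\pageref{secprel}\\
3. Boxes and shadowing\dotfill\pageref{secbox}\\
4. Markov structure of hyperbolic measures\dotfill\pageref{secmark}\\
5. Arcs which cross a rectangle\dotfill\pageref{secarc}\\
6. Subdivision of analytic curves\dotfill\pageref{secsub}\\
7. Measures of maximal entropy\dotfill\pageref{secmme}\\
8. SRB measures\dotfill\pageref{secsrb}\\
9. Failure of the spectral decomposition\dotfill\pageref{secex}}

\section{Introduction and statement of main results}\label{secintro}
Gl\"ockner \cite{Glo} constructed the invariant manifolds around a fixed point
of an analytic map over an ultrametric field, and proposed to continue towards
a non-archimedean counterpart of smooth dynamics beyond uniform hyperbolicity.
Here we pass from fixed points to invariant measures.
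For $p$-adic surfaces, we obtain a statistical description of chaotic dynamics
which needs neither a hyperbolicity nor a genericity hypothesis.\\[2.5mm]
{\bf Definitions and main results.} Our setting is as follows.

\begin{numba}\label{situ}
Let $M$ be a $d$-dimensional analytic manifold over a non-archimedean local
field~$\K$. Let $U\sub M$ be compact and open, and $f\colon U\to M$ be an
injective analytic map whose tangent maps are invertible.
Let $\Lambda^+$ (resp., $\Lambda$) be the compact set of points whose forward
(resp., two-sided) orbit is defined and stays in~$U$.
If $f$ is a diffeomorphism of a compact manifold, we can take $\Lambda=U=M$.
\end{numba}

Invariant measures are always Borel probability measures on~$\Lambda$,
and $h(\mu)$ denotes the entropy of~$\mu$. An ergodic measure is
\emph{hyperbolic} if none of its Lyapunov exponents vanishes.

\begin{thm}[Ultrametric Markov Theorem]\label{thmA}
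In the situation of {\rm\ref{situ}}, there is a countable family of
Borel sets $S\sub\Lambda$ such that:
\begin{itemize}
\item[\rm(a)] Each hyperbolic measure gives positive mass to one of the sets~$S$.
\item[\rm(b)] The first return map to each $S$ is Borel conjugate to the shift
on $W^\Z$, for a countable set $W$. The return time depends only on the $0$-th symbol.
\end{itemize}
The entropy of a hyperbolic measure is at most the supremum of the entropies of the
compact invariant sets on which $f$ is conjugate to a subshift of finite type.
\end{thm}

We call $\mu$ \emph{Bernoulli up to a period} if
$\mu=\frac1m\sum_{j=0}^{m-1}f^j_*\mu_0$, where $\mu_0$ is $f^m$-invariant and $(f^m,\mu_0)$ is
isomorphic to a Bernoulli shift.

\begin{thm}[$p$-adic Maximal Entropy Theorem]\label{thmB}
In {\rm\ref{situ}}, let $\K$ be a finite extension of $\Q_p$ and $d=2$.
If the topological entropy $h$ of $f|_\Lambda$ is positive, then the following holds:
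\begin{itemize}
\item[\rm(a)] The set of ergodic measures of entropy $h$ is finite and non-empty.
\item[\rm(b)] Each of them is Bernoulli up to a period~$m$. For all H\"older continuous
functions $\phi,\psi\colon\Lambda\to\R$, the correlations
$\int\phi\cdot(\psi\circ f^{mn})\,d\mu_0-\int\phi\,d\mu_0\int\psi\,d\mu_0$
decay exponentially as $n\to\infty$.
\item[\rm(c)] There is $c>0$ such that $f^{n}$ has at least $ce^{hn}$
hyperbolic fixed points in $\Lambda$, for all large multiples $n$ of~$m$.
\end{itemize}
\end{thm}

For $d=2$, an ergodic measure $\mu$ is an \emph{SRB measure} if its exponents satisfy
$\lambda_1>0>\lambda_2$ and $h(\mu)=\lambda_1$. Its \emph{basin} is the set of
$x\in\Lambda^+$ for which $\frac1n\sum_{k<n}\delta_{f^k(x)}\to\mu$.
Null sets in $M$ are defined by Haar measure in charts.

\begin{thm}[$p$-adic SRB Theorem]\label{thmC}
In {\rm\ref{situ}}, let $\K$ be a finite extension of $\Q_p$ and $d=2$.
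\begin{itemize}
\item[\rm(a)] Each SRB measure is Bernoulli up to a period, and its basin has
positive Haar measure. In particular, there are at most countably many.
\item[\rm(b)] Almost every $x\in\Lambda^+$ with
$\limsup_{n\to\infty}\frac1n\log|(f^n)'(x)|>0$ lies in the basin of an SRB measure.
\end{itemize}
\end{thm}

A $C^\infty$-diffeomorphism of a closed real surface has only finitely many
homoclinic classes of ergodic measures with entropy above a given positive
number~\cite{BC1}. The finiteness of the set of ergodic measures of maximal entropy
was first deduced from this fact. Its $p$-adic analogue is false.

\begin{thm}\label{thmD}
For each odd prime $p$, there is an analytic diffeomorphism of a compact surface
over $\Q_p$ with compact invariant sets $\Lambda_1,\Lambda_2,\ldots$ of topological entropy
at least $\frac18\log2$, such that no orbit approaches $\Lambda_L$ in forward time
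and $\Lambda_{L'}$ in backward time if $L\ne L'$.
\end{thm}
{\bf Applications to algebraic maps.}
Theorems \ref{thmB} and \ref{thmC} apply to the action on $X(\K)$ of each
automorphism of a smooth projective surface $X$ over a $p$-adic field.
They also apply to each H\'enon map $(x,y)\mapsto(P(x)+by,x)$ with $\deg P\geq2$ and $b\neq0$;
here $U$ is a large ball and $\Lambda$ the filled Julia set in~$\K^2$.

Suppose that a diffeomorphism of a compact $p$-adic surface preserves a finite measure
in the Haar class, as automorphisms of K3 surfaces do. The normalized restriction
of that measure to the basin of an SRB measure $\mu$ must be $\mu$ itself.
By Theorem~\ref{thmC}, the set of points with a positive exponent therefore splits into countably
many ergodic components of positive measure, up to a null set. Each is Bernoulli up
to a period and satisfies Pesin's entropy formula.\\[2.5mm]
{\bf Methods.}
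As in \cite{Glo}, orbits are found by Irwin's method \cite{Irw},
that is, by solving an equation in a weighted sequence space.
We use it along non-uniformly hyperbolic pseudo-orbits.
Two further ingredients are specific to ultrametric fields.

\emph{Exact shadowing.} Neighbourhoods adapted to a hyperbolic splitting are equal or
disjoint, and shadowing does not enlarge the errors.
Hence the first return map to a suitable Pesin block is a Markov shift as it stands,
with no refinement of a cover.

\emph{Counting zeros.} A short analytic curve can bend only near the zeros, in an
algebraic closure, of the derivatives of its coordinates. Weierstrass preparation then
bounds the number of straight pieces after $L$ iterations by $O(L^3)$.
This takes the place of Yomdin's reparametrizations \cite{Yom}.\\[2.5mm]
{\bf Relations to the literature.}
Theorems \ref{thmA}--\ref{thmC} are counterparts of theorems over the reals.
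There, horseshoes are due to Katok \cite{Kat} and Markov codings to Sarig \cite{Sar}
and Ben Ovadia \cite{BeO}; see also \cite{Buz}, \cite{CLP} and \cite{You}.
The real form of Theorem~\ref{thmB} combines work of Newhouse \cite{New}, Sarig, and
Buzzi, Crovisier and Sarig \cite{BC1}, \cite{BC2}, \cite{BC3}.
The idea that long stretches without expansion cost entropy comes from \cite{BC2}
and \cite{Bu1}; Proposition~\ref{key} is close in spirit to \cite{BLY}.
The real form of Theorem~\ref{thmC}\,(b), a version of Viana's conjecture, was proved by
Burguet \cite{Bu2}, and Section~\ref{secsrb} adapts his strategy.

Over local fields, Allen, DeMark and Petsche \cite{ADP} found quadratic H\'enon maps
which are full horseshoes, and others with non-chaotic attractors carrying
an SRB-type measure. Entropy was studied in \cite{HNW} for subhyperbolic maps in one
variable, and in \cite{FTX} on Berkovich spaces, which we do not consider.
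Non-archimedean Yomdin--Gromov parametrizations were constructed in \cite{CCL};
we do not need them. We know of no earlier result like Theorem \ref{thmB} or \ref{thmC}
for general $p$-adic surface maps.\\[2.5mm]
{\bf Perspectives.}
We do not prove Theorems \ref{thmB} and \ref{thmC} in positive characteristic.
Characteristic $0$ is essential for our proof of Lemma~\ref{count}:
in characteristic $p$, a curve like $t\mapsto(t^p,ct)$ bends everywhere although its derivative is
constant. We do not know whether the theorems remain true there.

\section{Preliminaries and notation}\label{secprel}
Let $\bO$ be the valuation ring of $\K$ and $q$ the order of its residue field.
We normalize $|.|$ so that $|\K^\times|=q^\Z$. Balls are closed, and those in $\K$
are called discs. A disc of radius $\rho\in q^\Z$ has Haar measure~$\rho$.
We also write $|.|$ for the maximum norm on $\K^d$ and the associated operator norms.\\[2.5mm]
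{\bf Coordinates.}
A compact manifold is a finite disjoint union of balls \cite{Ser}.
We may thus assume that $U\cup f(U)$ is a compact open subset of $\K^d$.
Fix $A>0$ with $e^A\in q^\Z$ such that $|f'(x)|,|f'(x)^{-1}|\le e^A$ on~$U$.
There are $\delta_0,C_0>0$ such that $U$ is a union of balls of radius $\delta_0$ and
\begin{equation}\label{taylor}
|f(x+v)-f(x+w)-f'(x)(v-w)|\le C_0\max\{|v|,|w|\}\,|v-w|
\end{equation}
for $x\in U$ and $|v|,|w|\le\delta_0$. Then also $|f'(x+v)-f'(x)|\le C_0|v|$.\\[2.5mm]
{\bf Lyapunov exponents.}
Oseledets' theorem holds over local fields (see \cite{Rag} and \cite[Chapter~V]{Mar}).
Thus, if $\mu$ is ergodic, then over almost every $x$ the space $\K^d$
has a measurable invariant splitting such that $\frac1n\log|(f^n)'(x)v|$ converges
as $n\to\pm\infty$, uniformly for unit vectors $v$ in each summand.
The limits, counted with multiplicity, are the exponents $\lambda_1\ge\cdots\ge\lambda_d$, and
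$|\bigwedge^k(f^n)'(x)|$ grows at the rate $\lambda_1+\cdots+\lambda_k$.
Ruelle's inequality has a short proof in our setting.

\begin{la}\label{ruelle}
If $\mu$ is ergodic, then $h(\mu)\le\sum_{\lambda_i>0}\lambda_i$.
If $d=2$ and $h(\mu)>0$, then $A\geq\lambda_1\ge h(\mu)>0>\lambda_2$.
\end{la}
\begin{proof}
Fix $n$. Let $\cP$ be the partition into cosets of a ball $B$ around~$0$.
If $B$ is small, then $f^n(x+B)\sub f^n(x)+(f^n)'(x)B+B$ for $x\in\Lambda$.
By the theory of elementary divisors, the right hand side consists of
$\max_{0\le k\le d}|\bigwedge^k(f^n)'(x)|$ cosets of $B$. Hence
$h_\mu(f^n,\cP)\le\int\log\max_k|\bigwedge^k(f^n)'|\,d\mu$.
Let $B$ shrink, divide by $n$ and let $n\to\infty$.
For the last assertion, apply the inequality to $f$ and to~$f^{-1}$.
\end{proof}
{\bf Towers.}
Let $W$ be a countable set and $\tau\colon W\to\N$. The \emph{tower} over $W^\Z$ is
$\{(a,i)\colon a\in W^\Z,\ 0\le i<\tau(a_0)\}$, with the map which increases $i$ where
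possible, and otherwise shifts $a$ and resets $i$ to~$0$.
By the formulas of Kac and Abramov, its ergodic measures $\mu$ correspond to the
ergodic measures $\nu$ on $W^\Z$ with $\bar\tau:=\int\tau(a_0)\,d\nu<\infty$. The
base has mass $1/\bar\tau$, and $h(\mu)=h(\nu)/\bar\tau$.

\begin{la}\label{gibbs}
Let $\phi\colon W\to\R$ with $\phi/\tau$ bounded. Assume that $h(\nu)\le\int\phi(a_0)\,d\nu$ for
all Bernoulli measures $\nu$ with finitely many symbols.
Then $Z:=\sum_we^{-\phi(w)}\le1$. If $\nu$ is ergodic, $\bar\tau<\infty$ and
$p_w:=\nu\{a_0=w\}$, then
\begin{equation}\label{KL}
\int\phi(a_0)\,d\nu-h(\nu)\;\ge\;-\log Z+\sum_wp_w\log\frac{p_w}{e^{-\phi(w)}/Z}\,,
\end{equation}
and both terms on the right are non-negative. The left hand side vanishes if and only if
$\nu$ is the Bernoulli measure with $p_w=e^{-\phi(w)}$.
\end{la}
\begin{proof}
For finite $W'\sub W$, set $Z':=\sum_{w\in W'}e^{-\phi(w)}$. The Bernoulli measure with
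weights $e^{-\phi(w)}/Z'$ has entropy $\int\phi\,d\nu+\log Z'$. So $Z'\le1$, and thus $Z\le1$.
The sum in (\ref{KL}) is a relative entropy. The right hand side equals
$\int\phi\,d\nu+\sum p_w\log p_w$; in particular, $-\sum p_w\log p_w$ is finite.
Finally, $h(\nu)\le-\sum p_w\log p_w$, with equality just for Bernoulli measures.
\end{proof}

\begin{numba}\label{chainfacts}
If $\nu$ is Bernoulli, all $p_w>0$ and $\bar\tau<\infty$, then the \emph{states} $(a_0,i)$ along an orbit in the
tower form an irreducible stationary Markov chain of period $m=\gcd\tau(W)$.
Hence $\mu$ is Bernoulli up to the period $m$ (see \cite{Orn}).
If, moreover, $\sum p_we^{c\tau(w)}<\infty$ for some $c>0$, then the $m$-step chain on each cyclic
class is geometrically ergodic \cite{NuT}. Consequently, there are $C>0$ and $\vartheta<1$ such that
$|\mu_0(E\cap E')-\mu_0(E)\mu_0(E')|\le C\vartheta^n$ whenever $E$ depends on the states
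up to some time $k$, and $E'$ on those from time $k+n$ onwards.
\end{numba}

\section{Boxes and shadowing}\label{secbox}
In this section and the next, $\K$ and $d$ are arbitrary.
Fix $\chi\in\;]0,A]$ and $N\in\N$, and set
\[
\ve:=\chi/10,\quad \gamma:=\chi/2,\quad \eta:=\ve/(2A),\quad
\beta:=e^{2AN},\quad\kappa:=\beta^{-3}.
\]
We also fix $r\in q^\Z$. All assertions hold once $r$ is sufficiently small
in terms of $f$, $\chi$ and~$N$.

Let $U_N$ be the compact open set of all $x$ such that $f^k(x)$ is defined and in $U$ for $|k|\le N$.
Let $\Omega$ be the compact space of triples $\omega=(x,E^s,E^u)$, where $x\in U_N$ and
$E^s,E^u\sub\K^d$ are vector subspaces of complementary dimensions.
If $x\in\Lambda$, set $F(\omega):=(f(x),f'(x)E^s,f'(x)E^u)$.

\begin{defn}\label{defgood}
We call $\omega$ \emph{good} if, for all $v\in E^s$ and $w\in E^u$,
\begin{gather*}
|(f^N)'(x)v|\le e^{-\chi N}|v|,\qquad |(f^N)'(x)w|\ge e^{\chi N}|w|,\\
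|(f^{1-N})'(x)w|\le e^{-\chi N}|f'(x)w|.
\end{gather*}
Otherwise $\omega$ is \emph{bad}. The good triples form an open and closed set.
\end{defn}

If $\omega$ is good, then $\K^d=E^s\oplus E^u$ and both projections have norm at most $e^{AN}$.
In fact, $|v+w|=\max\{|v|,|w|\}$ if $|v|\ne|w|$, and otherwise
$e^{AN}|v+w|\ge|(f^N)'(x)(v+w)|\ge|w|$.

Whenever $\K^d=E^s\oplus E^u$, we write $v=v^s+v^u$ and define a norm by
\[
\|v\|_\omega:=\max_{0\le k<N}e^{\chi k}\max\big\{|(f^k)'(x)v^s|,\,|(f^{-k})'(x)v^u|\big\}.
\]
Then $|v|\le\|v\|_\omega$ for all $v$, and $\|v\|_\omega\le\beta|v|$ on $E^s\cup E^u$.
Shifting the index $k$, we find for $x\in\Lambda$ that, with respect to $\|.\|_\omega$ and $\|.\|_{F(\omega)}$,
\begin{equation}\label{onestep}
\|f'(x)|_{E^s}\|,\ \|(f'(x)|_{E^u})^{-1}\|\;\le\;
\begin{cases}e^{-\chi}&\mbox{if $\omega$ is good,}\\ e^{A}&\mbox{in any case.}\end{cases}
\end{equation}
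Moreover, $\|f'(x)^{\pm1}\|\le\beta e^A$.

For such $\omega$ and $\rho\in\;]0,r]$, the \emph{box} $B(\omega,\rho)$ is the set of all
$(y,TE^s,TE^u)$ with $\|y-x\|_\omega\le\rho$ and $T$ a linear map such that
$\|T-\id\|_\omega\le\kappa$. The \emph{slope} of the graph of a linear map
$E^u\to E^s$ or $E^s\to E^u$ is the norm of that map. Thus the condition on the
subspaces says that they are graphs of slope $\le\kappa$ over $E^s$ and $E^u$.
Boxes are open in~$\Omega$.

\begin{la}\label{box}
Let $\omega'=(y,TE^s,TE^u)\in B(\omega,\rho)$. Then
\begin{equation}\label{samenorm}
|(f^k)'(y)Tv|=|(f^k)'(x)v|\quad\mbox{for $v\in E^s\cup E^u$ and $|k|\le N$.}
\end{equation}
Moreover, $\omega'$ is good if and only if $\omega$ is good,
$\|.\|_{\omega'}=\|.\|_\omega$, and $B(\omega',\rho)=B(\omega,\rho)$.
\end{la}
\begin{proof}
As $|y-x|\le r$ is small, $|(f^k)'(y)w|=|(f^k)'(x)w|$ for all $w$ and $|k|\le N$.
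For $0\ne v\in E^s\cup E^u$, we have $|Tv-v|\le\kappa\beta|v|<\beta^{-1}|v|$ and hence
$|(f^k)'(x)(Tv-v)|<|(f^k)'(x)v|$. This gives (\ref{samenorm}), the assertion on goodness,
and $\|Tv\|_{\omega'}=\|v\|_\omega$ for all $v$. The maps $T$ with $\|T-\id\|_\omega\le\kappa$
form a group of isometries of $\|.\|_\omega$. The remaining assertions follow.
\end{proof}

Given a sequence $(\omega_k)$ in $\Omega$, call a finite interval $I\sub\Z$
\emph{admissible} if $\omega_k$ is bad for at most $\eta|I|$ indices $k\in I$.
A union of adjacent admissible intervals is admissible.

\begin{defn}
A \emph{chain} is a sequence $\omega_k=(x_k,E^s_k,E^u_k)$, $k\in\Z$, with $x_k\in\Lambda$ and
$\K^d=E^s_k\oplus E^u_k$, together with a non-empty set $J\sub\Z$ of \emph{marked times}, such that:
\begin{itemize}
\item[(a)] $\omega_k=F(\omega_{k-1})$ for $k\notin J$, and $\omega_k\in B(F(\omega_{k-1}),r)$ for $k\in J$;
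\item[(b)] $[j,j+n[$ and $[j-n,j[$ are admissible for all $j\in J$ and $n\in\N$.
\end{itemize}
We write $\|.\|_k:=\|.\|_{\omega_k}$, $\;t_k:=\min_{j\in J}|k-j|$ and $r_k:=re^{-\gamma t_k}$.
\end{defn}

Fix a chain. Between $k$ and a nearest marked time, there is a good index at distance at
most $\eta(t_k+1)$ from $k$, which is joined to $k$ by an orbit of~$F$.
Each step changes the norms of the projections by at most the factor $e^{2A}$. Hence
\begin{equation}\label{angle}
\|v\|_k\le\beta^2e^{\ve t_k}|v|\quad\mbox{for all $v\in\K^d$.}
\end{equation}
Choose $T_k$ with $\|T_k-\id\|_k\le\kappa$ which takes the splitting of $F(\omega_{k-1})$ to that
of $\omega_k$, with $T_k=\id$ for $k\notin J$. Then $L_k:=T_{k+1}f'(x_k)$ respects the splittings.
By (b), an interval $[j,k[$ contains at most $\eta(k-j+\min\{t_j,t_k\})$ bad indices.
So (\ref{onestep}) shows that $L_{k,j}:=L_{k-1}\cdots L_j$ satisfies
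\begin{equation}\label{prod}
\|L_{k,j}|_{E^s_j}\|,\ \|(L_{k,j}|_{E^u_j})^{-1}\|\;\le\;e^{-(\chi-\ve)(k-j)+\ve\min\{t_j,t_k\}}
\quad\mbox{for $j\le k$.}
\end{equation}

\begin{la}\label{cone}
Let $D_k$ be linear maps with $|D_k-f'(x_k)|\le C_0r_k$.
\begin{itemize}
\item[\rm(a)] If $j\in J$, then the successive images under $D_j,D_{j+1},\ldots$ of a graph of slope
$\le\kappa$ over $E^u_j$ are graphs of slope $\le\kappa$ over the spaces $E^u_k$.
The same holds for the preimages of graphs over~$E^s_j$.
\item[\rm(b)] There is a unique family of graphs $G_k$ of slope $\le\kappa$ over $E^u_k$ with
$D_kG_k=G_{k+1}$ for all $k\in\Z$. The same holds for the spaces $E^s_k$.
\end{itemize}
\end{la}
\begin{proof}
Write $D_k=S_{k+1}L_k$, so that $S_{k+1}=T_{k+1}^{-1}+(D_k-f'(x_k))L_k^{-1}$.
Since $\gamma\ge3\ve$ and $r$ is small, (\ref{angle}) gives $\|S_k-\id\|_k\le\kappa e^{-2\ve t_k}$.
In block form, $S_k$ acts on graphs by $\sigma\mapsto(S_{21}+S_{22}\sigma)(S_{11}+S_{12}\sigma)^{-1}$.
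On $\{\|\sigma\|<1\}$, this map is $1$-Lipschitz, and the new slope is at most
$\max\{\|\sigma\|,\|S_k-\id\|\}$. The map $L_{k,i}$ acts linearly on $\sigma$, with norm at most
the square of the right hand side of (\ref{prod}).

Start at any time $j$ with a slope $\le\kappa e^{-2\ve t_j}$. By induction, using (\ref{onestep})
for each step, the slope at time $k$ is at most
\[
\max_{j\le i\le k}\;\kappa e^{-2\ve t_i}\,e^{-2(\chi-\ve)(k-i)+2\ve t_i}\;\le\;\kappa .
\]
This proves (a). Two sequences of images of slope $\le\kappa$ which are defined from time $j$ onwards
differ by at most $\kappa e^{-2(\chi-\ve)(k-j)+2\ve t_k}$ at time~$k$.
Hence the images of $E^u_j$ converge as $j\to-\infty$, and the limit is the only family as in~(b).
For $E^s$, use $D_k^{-1}=L_k^{-1}S_{k+1}^{-1}$ in the same way.
\end{proof}

\begin{prop}\label{shadow}
For each chain, there is a unique $\omega\in\Omega$ over a point of $\Lambda$ such that
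$F^k(\omega)\in B(\omega_k,r_k)$ for all $k\in\Z$. We call it the \emph{shadow} of the chain.
\end{prop}
\begin{proof}
Given vectors $e_j$ with $\|e_j\|_j\le ce^{-(\gamma+\ve)t_j}$, the equations
$v_k=L_{k-1}v_{k-1}+e_k$ have the solution
\begin{equation}\label{green}
v_k=\sum_{j\le k}L_{k,j}e_j^s-\sum_{j>k}L_{j,k}^{-1}e_j^u .
\end{equation}
By (\ref{prod}), the $j$-th term has norm at most
$ce^{-(\chi-\ve)|k-j|-\gamma t_j}\le ce^{-\gamma t_k}$.
The ultrametric inequality yields $\|v_k\|_k\le ce^{-\gamma t_k}$, with the same constant~$c$.
By (\ref{prod}) again, there is no other solution for which $\|v_k\|_k$ is bounded.

The points $x_k+v_k$ form an orbit if and only if $v_k=L_{k-1}v_{k-1}+e_k(v_{k-1})$, where
\begin{align*}
e_k(v):={}&\big(f(x_{k-1})-x_k\big)+(\id-T_k)f'(x_{k-1})v\\
&+\big(f(x_{k-1}+v)-f(x_{k-1})-f'(x_{k-1})v\big).
\end{align*}
The first two terms vanish unless $k\in J$. In that case, the first has norm $\le r$, and the second is linear of norm
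$\le\kappa\beta e^A\le\frac12e^{-\gamma}$. By (\ref{taylor}) and (\ref{angle}), the third has
Lipschitz constant at most $C_0\beta^2e^{\ve t_k}r_{k-1}\le\frac12e^{-\gamma-\ve t_k}$
on the ball $\|v\|_{k-1}\le r_{k-1}$.
Substituting $e_j(v_{j-1})$ into (\ref{green}), we therefore obtain a self-map of the complete space of
sequences with $\sup_ke^{\gamma t_k}\|v_k\|_k\le r$, with Lipschitz constant~$\frac12$.
Its fixed point gives the only orbit with $\|v_k\|_k\le r_k$. This orbit lies in $U$, and hence in~$\Lambda$.
Now apply Lemma~\ref{cone}\,(b) with $D_k:=f'(x_k+v_k)$.
\end{proof}

\section{Markov structure of hyperbolic measures}\label{secmark}
The \emph{block} $P=P(\chi,N)$ is the compact set of all $\omega\in\Omega$ over $\Lambda$ such that all
intervals $[0,n[$ and $[-n,0[$ are admissible for the sequence $(F^k(\omega))$.
It consists of good triples and does not depend on~$r$.
The orbit of $\omega\in P$ is a chain if we mark any non-empty set of its visits to~$P$.
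By (\ref{prod}), $E^s$ (resp., $E^u$) is the set of all $v$ for which $(f^n)'(x)v$ stays bounded
as $n\to\infty$ (resp., $n\to-\infty$). So $x$ determines $\omega$, compatibly with the dynamics,
and we identify $P$ with a subset of~$\Lambda$.

\begin{numba}\label{maxineq}
Let $\mu$ be hyperbolic. Take for $E^s$ and $E^u$ the sums of the Oseledets spaces with negative
and positive exponents, respectively. If the resulting triple is bad only on a set of measure $\le\eta/4$,
then $\mu(P)\ge\frac12$, by the maximal ergodic inequality for $f$ and for~$f^{-1}$.
This happens for all large $N$ if $\chi<\min_i|\lambda_i|$.
\end{numba}

The boxes of radius $r$ partition $P$ into finitely many sets, called \emph{rectangles}.
If $\omega\in P$ first returns to $P$ at time $n$, then the sequence
\[
\big(B(F^k(\omega),\,re^{-\gamma\min\{k,n-k\}})\big)_{0\le k\le n}
\]
is called an \emph{edge} of \emph{length} $n$, from the rectangle of $\omega$ to that of $F^n(\omega)$.
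By compactness, there are finitely many edges of each length.
Let $P^*$ be the set of points of $P$ which visit $P$ infinitely often in both time directions.
Each of them determines a two-sided infinite path in the graph just defined.

\begin{prop}\label{code}
The map from $P^*$ to the set of two-sided infinite paths is a Borel isomorphism.
If the orbits of $x,x'\in P^*$ both visit $P$ at the times $i\le j$, and run through the same edges in between, then
\begin{equation}\label{holder}
|f^k(x)-f^k(x')|\le re^{-\gamma\min\{k-i,\,j-k\}}\quad\mbox{for $i\le k\le j$.}
\end{equation}
\end{prop}
\begin{proof}
We use the following observation, which is obtained by joining admissible intervals.
\begin{itemize}
\item[$(*)$] If an orbit visits $P$ at the times $i<j$, then it does so at $k\in\;]i,j[$ if and only if
all intervals $[l,k[$ and $[k,l[$ contained in $[i,j[$ are admissible.
\end{itemize}
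Given a path, choose an orbit segment for each edge. Concatenate the segments, and mark the times at
which they begin. All initial and final intervals of a segment are admissible, so we obtain a chain.
By Lemma~\ref{box}, its shadow $\omega$ is good at the same times as the chain.
Thus $\omega$ visits $P$ at all marked times, and at no others, by $(*)$.
By Lemma~\ref{box} again, $\omega$ has the given path.
Any point with this path is a shadow of the same chain, and hence equals~$\omega$.
The map is Borel, and so is its inverse, as for any Borel bijection of standard Borel spaces.

For (\ref{holder}), consider the chain which follows $x$ on $[i,j[$ and $x'$ elsewhere, with
$J=\{i,j\}$. Its boxes are contained in those which occur in the path of~$x'$.
Hence its shadow is $x'$, which gives the estimate.
\end{proof}

\begin{numba}\label{loops}
For a rectangle $R$, let $W=W_R$ be the set of non-empty finite paths from $R$ to $R$ which do not pass through $R$
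in between. Let $\tau(w)$ be the sum of the lengths of the edges of a path~$w$.
By Proposition~\ref{code}, the set $R^*$ of points of $R$ which visit $R$ infinitely often in both
directions corresponds to $W^\Z$, and $\bigcup_kf^k(R^*)$ to the tower over~$W^\Z$.
The ergodic measures with $\mu(R)>0$ are just the ergodic measures of this tower.
\end{numba}
{\bf Proof of Theorem \ref{thmA}.}
Take the sets $R^*$ for all rational $\chi\in\;]0,A]$ and all $N$, with one choice of $r$ in each case.
Then (a) and (b) hold by \ref{maxineq} and \ref{loops}.
Let $\mu(R)>0$. By (\ref{holder}), the tower over a finite subset of $W$ is mapped homeomorphically
onto a compact invariant set, and it is a subshift of finite type.
Let $s$ be the supremum of the entropies of these sets. Lemma~\ref{gibbs} applies to $\phi:=s\tau$
and gives $h(\mu)\le s$.\Punkt

\section{Arcs which cross a rectangle}\label{secarc}
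From now on, $d=2$. An \emph{arc} is the image of a disc under a map $g$ into $\K^2$ such that
$|g(s)-g(t)|=c|s-t|$ for some $c\in q^\Z$. We give it the image of normalized Haar measure.
Its \emph{chords} are the differences of its points.

Let $R$ be a rectangle with $\dim E^u=1$. By Lemma~\ref{box}, the ball
$\{y\colon\|y-x\|_\omega\le r\}$ and the cone $\{v\colon\|v^s\|_\omega\le\kappa\|v^u\|_\omega\}$
are the same for all $\omega\in R$. Suppose that an arc of diameter $\ge r$ meets the ball and has all its
chords in the cone. Then we say that its intersection $\Gamma$ with the ball \emph{crosses}~$R$.
On the cone, $\|v\|_\omega=\|v^u\|_\omega$ is a constant multiple of $|v|=|v^u|$.
Hence $\Gamma$ is an arc, and $\Gamma-x$ projects isometrically into the $r$-ball of~$E^u$.
The projection is onto, as both sets are isometric to the same compact disc.
Thus $\Gamma-x$ is the graph of a $\kappa$-Lipschitz map $\psi$ from the $r$-ball of $E^u$ to that of~$E^s$.

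Let $x\in R$, and mark a set $J\ni0$ of visits of its orbit to~$P$.
We say that $y\in\Gamma$ \emph{follows $x$ up to time $n$} if $\|f^k(y)-f^k(x)\|_k\le r_k$ for $0\le k\le n$.
Set $u_n:=\log|(f^n)'(x)|_{E^u}|$.

\begin{la}\label{arc}
Let $\Gamma$ cross $R$.
\begin{itemize}
\item[\rm(a)] If $y,y'\in\Gamma$ follow $x$ up to time $n-1$, then $v:=f^n(y)-f^n(y')$ satisfies
$|v|=e^{u_n}|y-y'|$ and $\|v\|_n\le\beta|v|$.
\item[\rm(b)] Exactly one point $y(x)\in\Gamma$ follows $x$ forever. It does not depend on $J$, and
$|f^k(y(x))-f^k(x)|\le re^{-\gamma k}$ for $k\ge0$.
\item[\rm(c)] If $0\le n\in J$, then the set of points which follow $x$ up to time $n$ has diameter
$\le re^{-u_n}$ and measure $\ge q^{-1}\beta^{-2}e^{-u_n}$.
\end{itemize}
\end{la}
\begin{proof}
(a) Let $w_k:=f^k(y)-f^k(y')$. By (\ref{taylor}), for $k<n$ we have $|w_{k+1}|=|f'(x_k)w_k|$, and
$w_{k+1}=D_kw_k$ for a linear map $D_k$ with $|D_k-f'(x_k)|\le C_0r_k$.
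By Lemma~\ref{cone}\,(a), $w_k$ lies on a graph of slope $\le\kappa$ over $E^u_k$ for $k\le n$.
Now use Lemma~\ref{box}.

(b) Repeat the fixed point argument of Proposition~\ref{shadow} for the indices $k,j\ge0$,
with $e_0:=\psi(v_0^u)$. Then (\ref{green}) gives $v_0^s=\psi(v^u_0)$, i.e., $x+v_0\in\Gamma$.
Uniqueness follows from (a), as $u_n\to\infty$.
The point obtained for $J=\{0\}$ works for every~$J$.

(c) The diameter is estimated by (a). Let $y'\in\Gamma$ with $|y'-y(x)|\le\beta^{-2}re^{-u_n}$.
By (\ref{prod}), $e^{u_k-u_n}\le\beta e^{-\gamma(n-k)}$ for $0\le k\le n$.
If $y'$ follows $x$ up to time $k-1$, then (a) gives
$\|f^k(y')-f^k(y(x))\|_k\le re^{-\gamma(n-k)}\le r_k$.
By induction, $y'$ follows $x$ up to time~$n$. As $\Gamma$ has diameter $\le r$, the measure is as asserted.
\end{proof}

Let $w$ be any finite path from $R$ to $R$, and $n:=\tau(w)$. Choose $x\in R^*$ whose forward path begins
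with~$w$, and mark all its visits to~$P$. Let $\Delta_w\sub\Gamma$ be the set in (c), and $u(w):=u_n$.
By Lemma~\ref{box}, neither depends on the choice of~$x$.

\begin{la}\label{disj}
If $w\ne w'$ and $\tau(w)=\tau(w')$, then $\Delta_w\cap\Delta_{w'}=\emptyset$.
\end{la}
\begin{proof}
Let $y$ lie in both sets, $n:=\tau(w)$, and $E^s\oplus E^u$ be the splitting at some point of~$R$.
By Lemma~\ref{cone}\,(a), the triple
\[
\big(f^k(y),\ (f^{k-n})'(f^n(y))E^s,\ (f^k)'(y)E^u\big)
\]
lies in the box of $w$ at time $k$ and in that of $w'$, for $0\le k\le n$.
So both paths are good at the same times. By $(*)$, their edges begin at the same times.
Thus their boxes have the same radii, and coincide by Lemma~\ref{box}.
\end{proof}

\section{Subdivision of analytic curves}\label{secsub}
In Sections \ref{secsub}--\ref{secsrb}, $\K$ is a finite extension of $\Q_p$, and $\theta:=|p|<1$.

\begin{defn}
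Let $D$ be a disc of radius $\rho\in q^\Z$ around~$t$. A map $g\colon D\to\K^2$ is \emph{straight} if
$g(s)=\sum_ic_i(s-t)^i$ on $D$, where $c_1\ne0$ and
$|c_i|\rho^{i-1}\le\theta^{i-1}|c_1|$ for all $i\ge2$. Its \emph{size} is $|c_1|\rho$.
\end{defn}
The condition does not depend on $t\in D$ and passes to smaller discs.
It implies that $g(D)$ is an arc whose diameter is the size. More precisely,
\begin{equation}\label{chord}
\Big|\frac{g(s)-g(s')}{s-s'}-g'(t)\Big|\le\theta\,\frac{\max\{|s-t|,|s'-t|\}}{\rho}\,|g'(t)|.
\end{equation}

\begin{la}\label{coeff}
For each $L\in\N$, there is $d_L>0$ with the following property.
Let $g\colon\bO\to\K^2$ be straight of size $\ell\le d_L$, with $g(0)\in\Lambda^+$. Then for $k\le L$, the map
$f^k\circ g$ is given on $\bO$ by a series $\sum_ib_is^i$ with
$|b_i|\le e^{AL}\theta^{i-1}\ell$ for $i\ge1$, and $|(f^k\circ g)'|\ge e^{-AL}\ell$ on~$\bO$.
\end{la}
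\begin{proof}
By compactness, there is $C\ge1$ such that, for $x\in\Lambda^+$ and $k\le L$, the map
$v\mapsto f^k(x+v)$ is given on $|v|<1/C$ by a series whose coefficients of degree $m\ge1$ are bounded by~$C^m$.
The $i$-th coefficient of $v:=g-g(0)$ is bounded by $(\ell/\theta)\theta^i$.
So the linear term contributes at most $e^{AL}\theta^{i-1}\ell$ to $b_i$.
A term of degree $m\ge2$ contributes at most $(C\ell/\theta)^m\theta^i$, which is $\le\theta^{i-1}\ell$ if
$\ell\le d_L:=\theta/C^2$. The last assertion follows from the chain rule.
\end{proof}

Fix $\delta\in q^\Z$ with $\delta\le\min\{d_1,\delta_0\}$, and $\delta_L\in q^\Z$ with
$\delta_L\le\min\{d_L,e^{-AL}\delta\}$. Set $\delta_L':=e^{-2AL}\delta_L$.

\begin{numba}\label{pieces}
Let $g\colon\bO\to U$ be an affine map of size $\delta$, and $g_n:=f^n\circ g$.
For $t\in g^{-1}(\Lambda^+)$, let $D_n(t)$ be the largest disc around $t$ in $\bO$ on which
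$g_0,\ldots,g_n$ are defined, straight and of size $\le\delta$.
These discs are the \emph{pieces of generation~$n$}; any two of them are equal or disjoint.
Let $\rho_n(t)$ be the radius of $D_n(t)$, and set
\[
a_n(t):=\log(|g_n'(t)|/\delta),\qquad \ell_n(t):=\delta e^{a_n(t)}\rho_n(t)\le\delta .
\]
We call $\ell_n(t)$ the \emph{size} of the piece. After rescaling $D_n(t)$ to $\bO$,
Lemma~\ref{coeff} with $L=1$ shows that $g_{n+1}$ is straight and of size $\le\delta$ on the disc of
radius $e^{-2A}\rho_n(t)$ around $t$. Thus
\begin{equation}\label{radii}
e^{-2A}\rho_n(t)\le\rho_{n+1}(t)\le\rho_n(t).
\end{equation}
\end{numba}

\begin{la}\label{count}
There is $C_1\ge1$, independent of $g$, $n$ and $L$, such that the following holds for each piece $D$ of generation $n$ and size~$\ell$.
\begin{itemize}
\item[\rm(a)] If $\ell\le\delta_L$, then $D$ contains at most $C_1L^3$ pieces of generation $n+L$.
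\item[\rm(b)] If $\ell>\delta_L$, then for $t\in D\cap g^{-1}(\Lambda^+)$, the piece $D_{n+L}(t)$ is
determined by the ball of radius $\delta_L'$ around $g_n(t)$.
\end{itemize}
\end{la}
\begin{proof}
(a) After an affine change of parameter, $D=\bO$ and $g_n(0)\in\Lambda^+$.
Consider the derivatives $\varphi$ of the $2L$ coordinates of $g_{n+1},\ldots,g_{n+L}$.
By Lemma~\ref{coeff}, the $i$-th coefficient of $\varphi$ is bounded by $e^{AL}\theta^i\ell$.
Call $\varphi$ \emph{large} if its Gauss norm is at least $e^{-AL}\ell$.
By Weierstrass preparation \cite[Chapter~6]{Rob}, a large $\varphi$ has at most $2AL/\log(1/\theta)$ zeros
in the closed unit disc of an algebraic closure of~$\K$.
So the set $Z$ of all these zeros has $O(L^2)$ elements.

Let $t\in\bO$ and $\rho\in q^\Z$ be such that $\varrho:=\rho/\theta^2\le1$ and $|t-z|>\varrho$ for all $z\in Z$.
\emph{We claim that $g_{n+k}$ is straight on the disc of radius $\rho$ around~$t$, for $1\le k\le L$.}
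Expand $g_{n+k}=\sum b_i(s-t)^i$, and let $\varphi=\sum\varphi_i(s-t)^i$ be a coordinate of its derivative.
If $\varphi$ is large, it has no zero within distance $\varrho$ of $t$, whence
$|\varphi_i|\varrho^i\le|\varphi_0|\le|b_1|$. Otherwise $|\varphi_i|\varrho^i<e^{-AL}\ell\le|b_1|$.
So $|ib_i|\varrho^{i-1}\le|b_1|$ for all $i\ge1$. The integer $i$ has absolute value at least $\theta^{i-1}$ in~$\K$.
Hence $|b_i|\rho^{i-1}\le\theta^{i-1}|b_1|$, as claimed.
The size of $g_{n+k}$ is at most $e^{AL}\ell\le\delta$.

For each $\rho$, at most $\theta^{-2}(|Z|+1)$ discs of radius $\rho$ in $\bO$ violate the hypothesis of the claim.
By maximality, a piece of generation $n+L$ properly contained in $D$ is one of the $q$ largest proper
subdiscs of such a disc. By (\ref{radii}), only $O(L)$ radii occur. This proves~(a).

(b) If $|g_n(t)-g_n(t')|\le\delta_L'$, then $|t-t'|\le e^{-2AL}\rho_n(t)\le\rho_{n+L}(t)$.
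\end{proof}

\section{Measures of maximal entropy}\label{secmme}
Assume that the topological entropy $h$ of $f|_\Lambda$ is positive. By Lemma~\ref{ruelle} and the variational
principle, $h\le A$. The map $f|_{\Lambda^+}$ has the same invariant measures as $f|_\Lambda$,
and hence also has entropy~$h$.

\begin{prop}\label{key}
Let $\xi\in\;]0,1[$. For all sufficiently large $N$, the following holds.
If $\mu$ is ergodic, $h(\mu)>0$, and the set $S$ of all $x$ with
$|(f^N)'(x)|_{E^u}|<e^{hN/4}$ has measure $\mu(S)>\xi$, then
$h(\mu)\le h-\xi h^2/(32A)$.
\end{prop}
\begin{proof}
\emph{Reduction to a curve.}
Let $\cP$ be the partition into balls of a radius $\rho\le\delta$ in~$q^\Z$.
The measure $\mu$ is hyperbolic, so it charges a rectangle $R$ of some block
(whose constants depend on~$\mu$), with $r\le\rho$.
Choose $g$ as in \ref{pieces} such that $g(\bO)$ passes through a point of $R$ in the direction~$E^u$.
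Then part of $g(\bO)$ crosses~$R$. By Lemma~\ref{arc}, for each $x\in R$ there is $t\in g^{-1}(\Lambda^+)$ such that
$g(t)$ has the same forward $\cP$-itinerary as $x$, and $a_k(t)=\log|(f^k)'(x)|_{E^u}|$ for all $k\ge0$.

Let $M_n$ be the number of pieces of generation $n$ which contain a point $t\in g^{-1}(\Lambda^+)$ such that
\begin{equation}\label{weak}
a_{j+N}(t)-a_j(t)<hN/4
\end{equation}
for at least $\xi n$ indices $j\in[0,n[$. The points of one piece have at most $\delta/\rho$ different
$\cP$-itineraries of length~$n$. For large $n$, the points of $R$ with at least $\xi n$ visits to $S$ before time $n$
have measure $\ge\mu(R)/2$. The Shannon--McMillan--Breiman theorem therefore gives
\begin{equation}\label{Mn}
h_\mu(f,\cP)\le\limsup_{n\to\infty}\tfrac1n\log M_n .
\end{equation}

\emph{Slow intervals.}
Set $m:=\lfloor hN/(8A)\rfloor$. Call $[j,j+m]$ \emph{slow} for $t$ if $a_i(t)-a_j(t)\le hm/2$ for
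all $i\in[j,j+m]$. If (\ref{weak}) holds, let $j'$ maximize $a_i(t)-hi/2$ on $[j,j+N]$.
This function drops by more than $hN/4$ from $j'$ to $j+N$, and by at most $2A$ in each step.
Hence $[j',j'+m]$ is contained in $[j,j+N]$, and it is slow.
So each $t$ counted above has $k:=\lfloor\xi n/N\rfloor-1$ non-overlapping slow intervals in $[0,n]$.

\emph{Counting.}
Set $\zeta:=\xi h^2/(100A)$, and fix $L$ with $C_1L^3\le e^{\zeta L}$.
Below, $C$ denotes constants which are independent of $N$, $g$ and~$\mu$.
Let $D$ be a piece of generation~$j$.

The orbits in $\Lambda^+$ have at most $Ce^{(h+\zeta)l}$ itineraries of length $l$ with respect to the
balls of radius~$\delta_L'$. By Lemma~\ref{count}, the points of $D$ with a given itinerary on $[j,j+l[$
lie in at most $(C_1L^3)^{\lceil l/L\rceil}$ pieces of generation $j+l$.
So $D$ contains at most $Ce^{(h+2\zeta)l}$ pieces of that generation.

Now consider only those $t\in D$ for which $[j,j+m]$ is slow.
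Let $i\in[j,j+m]$ be minimal such that $\ell_l(t)\le\delta_L$ for all $l\in[i,j+m[$.
If $i>j$, then $\ell_{i-1}(t)>\delta_L$. In any case, slowness and (\ref{radii}) give
\[
\rho_i(t)\ge e^{-2A}(\delta_L/\delta)\,e^{-hm/2}\rho_j(t).
\]
For each $i$, this leaves at most $Ce^{hm/2}$ possibilities for $D_i(t)$.
From time $i$ onwards, Lemma~\ref{count}\,(a) applies.
So these $t$ lie in at most $C(m+1)e^{(h/2+\zeta)m}$ pieces of generation $j+m$.

We multiply these bounds, and sum over the positions of the slow intervals:
\[
M_n\le\binom nk\big(C(m+1)\big)^{k+1}e^{(h+2\zeta)n-khm/2}.
\]
Thus $\limsup\frac1n\log M_n\le h+2\zeta-\xi h^2/(16A)+o(1)$ as $N\to\infty$,
uniformly in $\mu$ and~$\cP$. Now use (\ref{Mn}) and let $\rho\to0$.
\end{proof}
{\bf Proof of Theorem \ref{thmB}.}
Set $\chi:=h/4$ and $\xi:=\eta/12$. Choose $N$ such that Proposition~\ref{key} applies to $f$ and to $f^{-1}$,
and let $P:=P(\chi,N)$ and $h_0:=h-\xi h^2/(32A)$. If $\mu$ is ergodic and $h(\mu)>h_0$, then by invariance of
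$\mu$, each of the three conditions in Definition~\ref{defgood} fails on a set of measure $\le\xi$.
By \ref{maxineq},
\begin{equation}\label{spr}
\mu(P)\ge\tfrac12\quad\mbox{for each ergodic $\mu$ with $h(\mu)>h_0$.}
\end{equation}

(a) For each rectangle $R$, Lemma~\ref{gibbs} applies to $\phi:=h\tau$ on $W_R$.
So at most one ergodic measure of entropy $h$ charges $R$, namely the one given by the
Bernoulli weights $e^{-h\tau(w)}$. With (\ref{spr}), this proves finiteness.

Choose ergodic $\mu_i$ with $h(\mu_i)\to h$. By (\ref{spr}), after passing to a subsequence, there is a
rectangle $R$ for which $\bar\tau_i=1/\mu_i(R)$ is bounded.
The left hand side of (\ref{KL}) is then $\bar\tau_i(h-h(\mu_i))$, which tends to~$0$.
Hence $Z=1$, and the weights $p_w$ of $\mu_i$ converge to $e^{-h\tau(w)}$, by Pinsker's inequality.
By Fatou's lemma, $\sum_w\tau(w)e^{-h\tau(w)}<\infty$. So these weights define an ergodic measure of entropy~$h$.

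(b) Let $\mu$ be ergodic of entropy $h$, and $\mu(R)>0$. By \ref{chainfacts}, $\mu$ is Bernoulli up to
the period $m=\gcd\tau(W_R)$. We claim that
\begin{equation}\label{tail}
\textstyle\sum_{w\in W_R}e^{-s\tau(w)}<\infty\quad\mbox{for some $s<h$.}
\end{equation}
Let $\mathcal C$ be the strongly connected component of $R$ in the graph. For $R',R''\in\mathcal C$, let $z_n$ be
the number of edges of length $n$ from $R'$ to~$R''$. Fix a path from $R''$ to $R'$, with $k$ edges and length $l$.
If $n>l$ and $z_n>0$, alternate this path with independent, uniformly chosen edges of length $n$ from $R'$ to $R''$.
By Proposition~\ref{code}, we obtain an ergodic measure of entropy $(\log z_n)/(n+l)$ which gives
mass $(k+1)/(n+l)$ to~$P$. So (\ref{spr}) shows that $z_n\le e^{h_0(n+l)}$ for large~$n$.

Therefore the finite matrix $Q(s)$ with entries $\sum_nz_ne^{-sn}$, indexed by $\mathcal C$, is
defined and continuous for $s>h_0$. Writing $*$ for $\mathcal C\setminus\{R\}$, we have
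\[
\sum_{w\in W_R}e^{-s\tau(w)}=Q_{RR}(s)+\sum_{k\ge0}Q_{R*}(s)\,Q_{**}(s)^k\,Q_{*R}(s).
\]
For $s=h$, this equals $1$. Each vertex in $*$ can be reached from $R$, and leads to $R$, through vertices in~$*$.
Hence $\sum_kQ_{**}(h)^k$ converges, i.e., $Q_{**}(h)$ has spectral radius $<1$.
This persists for $s$ near $h$, and (\ref{tail}) follows.

By (\ref{tail}), the exponential estimate in \ref{chainfacts} applies.
By (\ref{holder}), the states at the times in $[-n,n]$ determine a point up to distance $re^{-\gamma n}$.
Thus $\phi$ and $\psi\circ f^{mn}$ are uniformly approximated, with exponentially small errors,
by bounded functions of the states before time $mn/3$ and after time $2mn/3$, respectively.
The correlations therefore decay exponentially.

(c) Distinct paths of length $n$ from $R$ to $R$ give distinct fixed points of $f^n$ in $R$, which are
hyperbolic by (\ref{prod}). The number of these paths is $e^{hn}\mu(R\cap f^{-n}(R))/\mu(R)$.
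By the renewal theorem, $\mu(R\cap f^{-n}(R))/\mu(R)\to m\,\mu(R)$ along the multiples of~$m$.\Punkt

\section{SRB measures}\label{secsrb}
\begin{prop}\label{basin}
Let $\mu$ be an SRB measure and $R$ a rectangle with $\mu(R)>0$.
Then $\mu$ corresponds to the Bernoulli measure on $W_R^\Z$ with weights $e^{-u(w)}$.
There is $c>0$ such that the basin of $\mu$ has measure $\ge c$ in each arc $\Gamma$ which crosses~$R$.
\end{prop}
\begin{proof}
An ergodic measure on the tower has exponents $\lambda_1=\int u\,d\nu/\bar\tau>0>\lambda_2$.
By Lemma~\ref{ruelle}, we can apply Lemma~\ref{gibbs} to $\phi:=u$. This gives the first assertion.

Choose a compact set $X\sub R^*$ in the basin of $\mu$ with $\mu(X)>0$.
The map $x\mapsto y(x)$ of Lemma~\ref{arc} is Borel on $R^*$, as it depends continuously on the forward path.
By Lusin's theorem, there is a compact set $X'\sub X$ with $\mu(X')\ge\mu(X)/2$ on which it is continuous.
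Then $y(X')$ is a compact subset of the basin, by Lemma~\ref{arc}\,(b).

Consider the paths $w$ of length $n$ from $R$ to $R$ with which the forward path of some point of $X'$ begins.
The sets $\Delta_w$ are disjoint (Lemma~\ref{disj}). By Lemma~\ref{arc}\,(c), their union has measure at least
\[
q^{-1}\beta^{-2}\sum_we^{-u(w)}\;\ge\;q^{-1}\beta^{-2}\,\frac{\mu(X'\cap f^{-n}(R))}{\mu(R)} .
\]
By ergodicity, the last fraction tends to $\mu(X')$ in the Ces\`aro sense.
Each $\Delta_w$ meets $y(X')$, and the diameters tend to $0$ uniformly as $n\to\infty$.
Hence $y(X')$ has measure at least $q^{-1}\beta^{-2}\mu(X)/2$.
\end{proof}
{\bf Proof of Theorem \ref{thmC}.}
(a) The ball attached to $R$ in Section~\ref{secarc} is a union of parallel segments which cross~$R$.
Use Proposition~\ref{basin}, Fubini's theorem and~\ref{chainfacts}.

(b) Suppose that the assertion fails. By Fubini's theorem, applied to lines parallel to one of the axes, there are
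$c>0$, a map $g$ as in \ref{pieces}, and a set $T\sub g^{-1}(\Lambda^+)$ of positive measure such that
$\limsup a_n(t)/n>c$ on $T$, and $g(T)$ misses the basins of all SRB measures.
On $T$, the radii $\rho_n\le e^{-a_n}$ decrease to~$0$.
By the density theorem and Egorov's theorem, there is $T'\sub T$ of positive measure such that
\begin{equation}\label{dense}
\begin{array}{l}
\mbox{the density of $T$ in discs $D$ with $t\in D\sub D_k(t)$}\\
\mbox{tends to $1$ as $k\to\infty$, uniformly for $t\in T'$.}
\end{array}
\end{equation}
By the Borel--Cantelli lemma, $T_n:=\{t\in T'\colon a_n(t)\ge cn\}$ has measure $\ge n^{-2}$ for infinitely many~$n$.
We consider only such $n$, and let $\sigma_n$ be normalized Haar measure on~$T_n$.

\emph{A limit measure.}
For $x\in\Lambda^+$ and a line $E\sub\K^2$, set $\alpha(x,E):=\log|f'(x)|_E|$.
Let $Y$ be the compact space of all $(x,E,(\ell_k)_{k\ge0})$ with $\ell_k\in|\K|\cap[0,\delta]$ and
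\[
e^{\alpha_k-2A}\ell_k\le\ell_{k+1}\le e^{\alpha_k}\ell_k,\quad\mbox{where }
\alpha_k:=\alpha(f^k(x),(f^k)'(x)E).
\]
Let $\Phi\colon Y\to Y$ act by $f$, its derivative and the shift.
The open set $Y_+:=\{\ell_0>0\}$ and its complement are invariant.
Define $b:=\alpha+\log\ell_0-\log\ell_1$ on $Y_+$, and $b:=0$ elsewhere.
Then $0\le b\le2A$, and $b$ is lower semicontinuous.
By (\ref{radii}), $\iota(t):=(g(t),\K g'(t),(\ell_k(t))_k)$ lies in $Y$, and
$b(\Phi^k\iota(t))=\log(\rho_k(t)/\rho_{k+1}(t))$.
Along a subsequence, $\pi_n:=\frac1n\sum_{k<n}\Phi^k_*\iota_*\sigma_n$ converges to a $\Phi$-invariant measure~$\pi$.

\emph{Its entropy.}
Let $H_n$ be the entropy, with respect to $\sigma_n$, of the partition into pieces of generation~$n$.
Since $\sigma_n(D_n(t))\le n^2\rho_n(t)$,
\[
H_n+2\log n\;\ge\;\int\log(1/\rho_n)\,d\sigma_n\;=\;n\int b\,d\pi_n\;\ge\;cn .
\]
Thus $\liminf H_n/n\ge\max\{c,\int b\,d\pi\}$.

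Given $L$, let $\cQ$ be the partition of $Y$ which has $\{\ell_0\le\delta_L\}$ as one member, and divides
the rest according to the ball of radius $\delta_L'$ around~$x$. Its members are open and closed.
By Lemma~\ref{count}, the points with a given $\cQ$-itinerary of length $n$ lie in at most
$(C_1L^3)^{\lceil n/L\rceil}$ pieces of generation~$n$.
Misiurewicz's argument for the variational principle (see \cite[proof of Theorem~8.6]{Wal}) now gives
\[
\limsup H_n/n\le h_\pi(\Phi,\cQ)+L^{-1}\log(C_1L^3).
\]
As $\cQ$ is trivial outside $Y_+$ and $L$ is arbitrary, $\pi(Y_+)>0$.
Let $\pi_+$ be the normalized restriction of $\pi$ to $Y_+$, and $\mu_+$ its projection to~$\Lambda$.
Then $h_\pi(\Phi,\cQ)\le\pi(Y_+)(h(\mu_+)+o(1))$ as $L\to\infty$, because
$\pi_+\{\ell_0\le\delta_L\}\to0$. Altogether,
\begin{equation}\label{lower}
h(\mu_+)>0\quad\mbox{and}\quad h(\mu_+)\ge\int b\,d\pi_+ .
\end{equation}

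\emph{An SRB component.}
Let $\pi'$ be an ergodic component of $\pi_+$, with projection~$\mu$.
On $Y_+$, the bounded function $b-\alpha$ is a measurable coboundary.
By Poincar\'e recurrence and the ergodic theorem, $\int\alpha\,d\pi'=\int b\,d\pi'\ge0$.
This number is a Lyapunov exponent of~$\mu$. If $h(\mu)>0$, it must be $\lambda_1$, by Lemma~\ref{ruelle}.
So $h(\mu)\le\int b\,d\pi'$ in all cases. The entropy of $\mu_+$ is the average of the entropies of these
projections. By (\ref{lower}), equality holds for almost all components, and a positive proportion of them have
$h(\mu)>0$.

We fix such a component $\pi'$ which is carried by the support of~$\pi$. Its projection $\mu$ is an SRB measure.
For $\pi'$-almost all points, $E\ne E^s$, whence the distance between the iterates of $E$ and of $E^u$ tends to~$0$.
By invariance of $\pi'$, we have $E=E^u$ almost everywhere.

\emph{The contradiction.}
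Choose a block $P$ with $\mu(P)>0$, and $\ell>0$ such that $\pi'\{x\in P,\ \ell_0\ge\ell\}>0$.
Take $r\le\kappa\beta^{-2}\ell$ sufficiently small, and a rectangle $R$ with $\pi'\{x\in R,\ \ell_0\ge\ell\}>0$.
Let $V\sub Y$ be the open set on which $\ell_0\ge\ell$, the point $x$ lies in the ball of $R$, and $E$ in the cone of~$R$.
Then $\pi'(V)>0$, and hence $\liminf\pi_n(V)\ge\pi(V)>0$.
So there are arbitrarily large $k$ and points $t\in T'$ with $\Phi^k\iota(t)\in V$.

At the points of $R$, we have $\|.\|_\omega\le\beta^2|.|$.
By (\ref{chord}), the subarc of $g_k(D_k(t))$ of diameter $r$ around $g_k(t)$ thus has all its chords in the cone.
Hence $g_k(D)$ crosses $R$, for a disc $D$ with $t\in D\sub D_k(t)$.
By Proposition~\ref{basin}, a fixed proportion of $D$ is mapped into the basin of $\mu$ by $g_k$, and hence by~$g$.
These points are not in $T$, contrary to (\ref{dense}).\Punkt

\section{Failure of the spectral decomposition}\label{secex}
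A real parabola meets all horizontal lines on one side of its vertex.
Over $\Q_p$, it misses those at heights of odd valuation.
We use this to make a fold compare the past of an orbit with its future.\\[2.5mm]
{\bf Proof of Theorem \ref{thmD}.}
Let $M_0$ be the disjoint union of five copies $B_0,\ldots,B_4$ of $\Z_p^2$, and set $\lambda:=p^4$.
Consider the following arrows between them, where $i\in\{0,1\}$.
\[
\begin{array}{c|ccccccc}
e&c&b_i&m&g&m'&a_i&z\\\hline
\mbox{from, to}&0,1&1,1&1,2&2,2&2,3&3,3&3,4\\
\upsilon(e)&0&ip&2p&0&p+p^2&ip&2p\\
\sigma(e)&2p&ip&p&0&2p&ip&0
\end{array}
\]
For an arrow $e$ from $j$ to $k$, let $f$ map $(s,\upsilon(e)+\lambda u)\in B_j$ to $(\sigma(e)+\lambda s,u)\in B_k$,
for $s,u\in\Z_p$. Let $f$ map $B_4$ onto $B_0$ by the \emph{fold} $(s,u)\mapsto(u,s+u^2)$.
This defines an injective analytic map $f\colon U\to M_0$ as in~\ref{situ}.

\emph{A conserved quantity.}
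Between two consecutive folds, an orbit runs through a word $c\,B\,m\,g^L\,m'\,A'\,z$, where $B$ is a word in the
$b_i$ and $A'$ a word in the~$a_i$. Let $(s,u)\in B_4$ lie between two such words.
Let $e_0,e_1,\ldots$ be the following word, and $e_0',e_1',\ldots$ the preceding word read backwards.
As long as both words last, we have
\[
s\equiv\sum_{j\le n}\sigma(e_j')\lambda^j,\qquad s+u^2\equiv\sum_{j\le n}\upsilon(e_j)\lambda^j\pmod{\lambda^{n+1}} .
\]
So the first non-zero difference $\upsilon(e_j)-\sigma(e_j')$ cannot have valuation~$1$.
The first pair $(c,z)$ has difference~$0$. Next, arrows leaving $B_1$ are compared with arrows entering~$B_3$.
The difference is $0$ for $(b_i,a_i)$ and $(m,m')$, and has valuation $1$ otherwise.
After $(m,m')$, arrows leaving $B_2$ are compared with arrows entering~$B_2$.
The difference is $0$ for $(g,g)$, it is $p^2$ for $(m',m)$, and it has valuation $1$ otherwise.
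Hence both words have the same exponent~$L$.

\emph{The invariant sets.}
For $L\ge1$, let $\Lambda_L$ be the compact invariant set of points whose orbit consists of folds and such words,
with exponent $L$ and with $B$ and $A'$ of length~$L$.
Prescribe the words $A'$ arbitrarily, and let each $B$ be the mirror image of the preceding $A'$, with $b_i$ in place of $a_i$.
An orbit with this itinerary corresponds to a sequence $(u_j)\in\Z_p^\Z$ of second coordinates in $B_4$ such that
\[
u_j^2=p^2\lambda^{2L+2}\big(1+p^2y_j+p^2\lambda^{L+1}(u_{j+1}-u_{j-1})\big),
\]
where $y_j\in\Z_p$ is determined by the itinerary. As $p$ is odd, the square root is an isometry of $1+p\Z_p$.
Taking square roots, we obtain a contraction of $\Z_p^\Z$ for the supremum norm, and hence a solution.
A word and a fold take $3L+5$ steps. Thus $\Lambda_L$ has entropy at least $\frac{L}{3L+5}\log2\ge\frac18\log2$.
An orbit in $U$ which approaches $\Lambda_L$ in forward time and $\Lambda_{L'}$ in backward time
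passes the fold infinitely often in both directions. Hence $L=L'$.

\emph{Extension to a compact surface.}
The sets $M_0\setminus U$ and $M_0\setminus f(U)$ consist of the same number $n$ of balls of radius~$|\lambda|$.
Add two further copies $B_\pm$ of $\Z_p^2$, and choose $k$ with $p^{2k}-1\ge n$.
Let $f$ be multiplication by $p^k$ on $B_+$, and by $p^{-k}$ from $p^kB_-$ onto~$B_-$.
Each shell $B_\pm\setminus p^kB_\pm$ consists of $p^{2k}-1$ balls.
Using affine maps, send the balls of $M_0\setminus U$ onto $n$ balls of the shell of $B_+$,
and $n$ balls of the shell of $B_-$ onto those of $M_0\setminus f(U)$.
Send the remaining balls of the shell of $B_-$ onto the remaining ones of the shell of~$B_+$.
We obtain an analytic diffeomorphism of $M_0\cup B_+\cup B_-$.
An orbit which is not contained in $U$ tends to $0\in B_+$ in forward time or to $0\in B_-$ in backward time.
So no connections between the sets $\Lambda_L$ are added.\Punkt

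\end{document}
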